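\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}\newcommand{\ls}{\lesssim}
\newcommand{\Op}{\operatorname{Op}}\newcommand{\Ob}{\operatorname{Op}_{\Box}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}\newcommand{\pp}{\mathsf p}
\newcommand{\lr}[1]{\langle #1\rangle}\newcommand{\norm}[1]{\lVert #1\rVert}
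\newcommand{\dd}{\,\mathrm d}

\title{Derivation of the Vlasov equation from the quantum many-body dynamics of the 2d electron gas and of fermions with super-Coulombic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study $N$ fermions on the torus of dimension $d\in\{2,3\}$ in the joint mean-field and semiclassical limit. They repel each other through the potential $|x|^{-s}$, without cut-off. For every $0<s\leq d-1$ we prove that the dynamics converge to the Vlasov equation as long as its solution stays regular, both for pure states at zero temperature and for mixed states at positive temperature. At the endpoint $s=d-1$ the force is not locally integrable. This case contains the two-dimensional electron gas with interaction $1/|x|$, and the inverse square potential in three dimensions. We carry over to fermions the combination of a counting functional, energy conservation and integration by parts that Bo{\ss}mann \cite{Bo} used for confined bosons. The new ingredient is a proof that the Pauli principle makes short-range collisions average out in time, in every state of bounded energy per particle.
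\end{abstract}

\section{Introduction}
Let $N$ spinless fermions move on $\T^d=\R^d/(2\pi\Z)^d$, $d\in\{2,3\}$, with Hamiltonian
\begin{equation}\label{H}
H=\sum_{j=1}^N-\tfrac{\e^2}{2}\Delta_j+\cV,\qquad \cV=\frac1N\sum_{i<j}V(x_i-x_j),\qquad \e=N^{-1/d}.
\end{equation}
The interaction is the periodic Riesz potential with a neutralising background,
\begin{equation}\label{V}
V(x)=\lambda\sum_{k\in\Z^d\setminus\{0\}}|k|^{s-d}e^{ik\cdot x},\qquad\lambda>0,
\end{equation}
which behaves like a positive multiple of $|x|^{-s}$ near the origin. The example we have in mind is $d=2$, $s=1$. Then $NH=\sum_j-\frac12\Delta_j+\sum_{i<j}V(x_i-x_j)$ describes electrons of fixed charge and mass that are confined to a plane and interact through the Coulomb law of the surrounding space. The limit $N\to\infty$ is the high-density limit of this two-dimensional electron gas \cite{GV}.

The state of the system is a density matrix $\Gamma_t$ on the antisymmetric subspace of $L^2(\T^{dN})$, and it solves
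\begin{equation}\label{SE}
i\e\,\partial_t\Gamma_t=[H,\Gamma_t].
\end{equation}
For large $N$, positions and velocities should be distributed according to a solution of the Vlasov equation
\begin{equation}\label{Vl}
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U=V*\rho_f,\qquad\rho_f=\int f\dd v.
\end{equation}
Theorem \ref{thm} proves this for all $0<s\leq d-1$. Our interest is in the super-Coulombic range $d-2<s\leq d-1$, and above all in its endpoint. To our knowledge, \eqref{Vl} has not been derived from fermionic dynamics anywhere in this range. Apart from monokinetic data, we also know of no derivation from classical or quantum particles, without cut-off, for a force that is not locally integrable.

The difficulty at the endpoint can be seen by counting collisions. Neighbouring particles are at distance $\e$, where their interaction energy is $N^{-1}\e^{-s}=\e^{d-s}$. A close encounter thus changes a velocity by about $\e^{d-s}$, and each particle has $\e^{-1}$ such encounters per unit time. For $s=d-1$ they would compete with the mean field if they added up coherently. The same holds for every dyadic range of distances between $\e$ and $1$. One therefore has to exhibit a cancellation, without knowing the short-range correlations of $\Gamma_t$.

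For regular potentials, the Vlasov equation was derived from \eqref{SE} by Narnhofer and Sewell \cite{NS} and by Spohn \cite{Sp}. The finer Hartree and Hartree--Fock approximations were justified in \cite{EESY,BPS,BJPSS,PP}. The closest results for singular potentials are set in $\R^3$. Chong, Lafleche and Saffirio \cite{CLS} treat $s<\frac12$ for regular mixed states, locally in time. For $\frac12\leq s\leq1$ they need a cut-off or a vanishing time interval. Porta, Rademacher, Saffirio and Schlein \cite{PRSS} treat $s=1$ for Slater determinants, under a hypothesis on the Hartree--Fock solution which they verify for translation invariant data. Chen, Lee and Liew \cite{CLL} use an $N$-dependent regularisation of the Coulomb potential.

For classical particles, Duerinckx and Jabin \cite{DJ} recently reached forces slightly more singular than $L^2_{\rm loc}$, which includes the logarithmic potential in the plane. Nam and Nguyen \cite{NN} cover $s<1$ in three dimensions and a class of potentials beyond the logarithm in two. The repulsive case $s=1$, $d=3$ is the subject of the preprint \cite{Cl}. For monokinetic data, where \eqref{Vl} reduces to a pressureless Euler system, the modulated energy method covers super-Coulombic potentials \cite{Se}, and it has a quantum version in the Coulomb case \cite{GP}. In the scaling \eqref{H} such data are excluded by the Pauli principle.

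Our starting point is Bo{\ss}mann's derivation of a one-dimensional NLS equation \cite{Bo}, which builds on Pickl's counting method \cite{Pi1,Pi2}. There, the difference of the many-body and the effective energy is added to a functional that counts misplaced particles. The singular interaction is written as a Laplacian and integrated by parts, and the energy pays for the derivatives that fall on the wave function. We keep this scheme, but count particles in boxes of phase space, and we add a time averaging argument for the collisions.

Section \ref{sec:main} contains the assumptions and the theorem. In Section \ref{sec:proof} we introduce the functional and reduce the theorem to three propositions, whose proofs fill Section \ref{sec:prop}. The appendices show that the assumptions can be met.

\section{Main result}\label{sec:main}
The measure $\mathrm dx$ on $\T^d$ has total mass one, so the plane waves $e_k(x)=e^{ik\cdot x}$ are orthonormal. Unless stated otherwise, functions of $(x,v)$ are integrated over $\T^d\times\R^d$. We write $\lr{\xi}=(1+|\xi|^2)^{1/2}$ and $\pp=-i\e\nabla$. The norm $\norm{\cdot}_{C^n}$ is the supremum of all derivatives up to order $n$. The Weyl quantisation of $\varphi(x,v)=\sum_m\varphi_m(v)e_m(x)$ is given by
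\[
\Op(\varphi)e_r=\sum_{m\in\Z^d}\varphi_m(\e r+\e m/2)\,e_{r+m}.
\]
Its operator norm is at most a constant times $\norm{\varphi}_{C^{d+1}}$. For an $n$-particle operator $X$ we set
\[
\mu_n(X)=N^{-n}\sum_{i_1,\dots,i_n\text{ distinct}}X_{i_1\dots i_n},\qquad\mu(\varphi)=\mu_1(\Op(\varphi)).
\]
Thus $\mu(\varphi)$ is the empirical average of the observable $\varphi$. For an operator $A$ on $L^2(\T^{dN})$, let $\lr{A}_t=\Tr(\Gamma_tA)$ and $\norm{A}_t=\lr{A^*A}_t^{1/2}$.

The Fermi function at temperature $\theta>0$ is $n_\theta(g)=(1+e^{g/\theta})^{-1}$, and $n_0=\mathbf 1_{(-\infty,0)}$.

\begin{definition}\label{def:reg}
A distributional solution $f$ of \eqref{Vl} on $[0,T]$ with $\int f_t=1$ is \emph{regular} if $f=n_\theta(g)$ for some $\theta\geq0$ and a smooth real function $g(t,x,v)$ such that
\[
|\partial^a_{x,v}(g-\tfrac12|v|^2)|\leq C_a,\qquad|\partial^a_{x,v}\partial_tg|\leq C_a\lr v\qquad\text{for all multi-indices }a.
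\]
If $\theta=0$, we also require $\nabla_vg\neq0$ on the Fermi surface $\{g=0\}$.
\end{definition}

For such a solution, $\rho_f$, $\partial_t\rho_f$, $U$ and $\partial_tU$ have bounded $x$-derivatives of all orders. For $\theta=0$ this follows from the implicit function theorem. We define $b$ by
\begin{equation}\label{b}
g=\tfrac12|v|^2+U+b.
\end{equation}
With $\fs(u)=-u\log u-(1-u)\log(1-u)$, the energies and entropies per particle are
\[
E_N=\tfrac1N\Tr\Gamma_tH,\quad S_N=-\tfrac1N\Tr\Gamma_t\log\Gamma_t,\quad
\mathcal E=\tfrac12\int(|v|^2+U_t)f_t,\quad\mathcal S=\int\fs(f_t).
\]
All four are independent of $t$. Our assumptions are the following.

\begin{itemize}
\item[A1] \emph{Interaction.} $d\in\{2,3\}$, and $V$ is given by \eqref{V} with $0<s\leq d-1$.
\item[A2] \emph{Effective evolution.} $f$ is a regular solution of \eqref{Vl} on $[0,T]$.
\item[A3] \emph{Initial data.} $\sup_NE_N<\infty$ and $\limsup_{N\to\infty}\delta_N\leq0$, where
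\[
\delta_N:=E_N-\mathcal E-\theta(S_N-\mathcal S)+\lr{\mu(b_0)}_0-\int b_0f_0.
\]
\end{itemize}
The constant implied by $\ls$ may depend on $V$, $g$, $\theta$, $T$ and $\sup_NE_N$. Exponents called $C$ or $c$ are positive, depend only on $d$, and may change from line to line.

\begin{remark}
(a) The potential is bounded below and $|V(x)|\ls|x|^{1-d}$. By the inequalities of Sobolev ($d=2$) and Hardy ($d=3$), the quadratic form of $H$ is closed on $H^1$. This defines $H$.

(b) A3 holds if, for all smooth $\varphi$ that are bounded with all their derivatives,
\begin{equation}\label{data}
\lr{\mu(\varphi)}_0\to\int\varphi f_0,\qquad\limsup E_N\leq\mathcal E,\qquad\liminf\theta S_N\geq\theta\mathcal S.
\end{equation}
Such states exist for every $f_0$ allowed by A2. For $\theta=0$ one may take any Slater determinants whose Wigner functions and kinetic energies converge to those of $f_0$. A3 also covers interacting ground states and Gibbs states that are released from an external potential. See Appendix \ref{app:data} for these facts.
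\end{remark}

\begin{thm}\label{thm}
Assume A1--A3 and let $\Gamma_t$ solve \eqref{SE}. There is $c>0$ such that, for all $\varphi$ with $\norm{\varphi}_{C^{d+3}}<\infty$,
\begin{equation}\label{T1}
\sup_{t\in[0,T]}\Big\lVert\mu(\varphi)-\int\varphi f_t\Big\rVert_t^2\ls\norm{\varphi}_{C^{d+3}}^2\big((\delta_N)_++N^{-c}\big)^{1/2}.
\end{equation}
Consequently, for every $n$ and all such $\varphi^1,\dots,\varphi^n$, uniformly in $t\in[0,T]$,
\begin{equation}\label{T2}
\lim_{N\to\infty}\big\langle\Op(\varphi^1)_1\cdots\Op(\varphi^n)_n\big\rangle_t=\prod_{j=1}^n\int\varphi^jf_t.
\end{equation}
\end{thm}

\begin{remark}
(a) Statement \eqref{T2} is the weak convergence of the $n$-particle Wigner function to $f_t^{\otimes n}$. A statement in trace norm is given in Corollary \ref{cor:trace}.

(b) Neither $\lambda$ nor $T$ has to be small, and no commutator bounds are imposed on the initial state.

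(c) The exponent $c$ is small. For the milder potentials treated in \cite{BPS,CLS}, those papers give much better rates, and they work in the whole space. At $\theta=0$, Definition \ref{def:reg} excludes vacuum regions.

(d) We prove nothing for $s>d-1$. If the velocity kicks described in the introduction add up like a random walk, collisions enter the limit equation at $s=d-\frac12$. This is only a heuristic.
\end{remark}

\section{Proof of the main theorem}\label{sec:proof}
We may assume that $N$ is large. For a condensate one counts the particles outside a single orbital. Here we count the particles in each box of a partition of phase space. We use an orthonormal family of wave packets, so that these numbers commute and obey the Pauli principle exactly.

\begin{definition}
Let $J=\lceil\e^{-1/4}\rceil$ and $M=J^2$. For $n\in\Z^d$ and $y\in\frac{2\pi}M\{0,\dots,M-1\}^d$, set
\[
\phi_{y,n}=M^{-d/2}\sum_{p\in Mn+\{0,\dots,M-1\}^d}e^{-ip\cdot y}e_p.
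\]
These functions form an orthonormal basis, and we place $\phi_{y,n}$ at the point $(y,\e Mn)$. Partition phase space into half-open boxes $B$ along the grid with spacing $2\pi/J$ in $x$ and $\e MJ$ in $v$. Each box has diameter $\ls\e^{1/4}$ and volume $J^{2d}/N$, and it contains $J^{2d}$ basis functions.

Let $\mathcal N_B$ be the number of particles in these $J^{2d}$ orbitals. The state $\Gamma_t$ defines a joint law of the $\mathcal N_B$, with expectation $\E_t$. The \emph{empirical density} is the random function
\[
F=\sum_BJ^{-2d}\mathcal N_B\mathbf 1_B,\qquad0\leq F\leq1,\qquad\int F=1.
\]
Finally, $\Ob(\varphi)$ multiplies each basis function by the average of $\varphi$ over its box. Thus $\mu_1(\Ob(\varphi))=\int\varphi F$.
\end{definition}

The following lemma, proved in Section \ref{sec:apriori}, allows us to replace observables by integrals against $F$.

\begin{lem}\label{lem:F}
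For all $t$ we have $\norm{\mu(\varphi)-\mu_1(\Ob(\varphi))}_t\ls\e^{1/10}\norm{\varphi}_{C^{d+3}}$ and $\big|\lr{|\pp_1|^2}_t-\E_t\int|v|^2F\big|\ls\e^{1/4}$.
\end{lem}

Write $h=F-f_t$. We weight the misplaced particles by the relative free energy
\[
\ell(x)=\int\big[g_th-\theta\fs(F)+\theta\fs(f_t)\big]\dd v,\qquad\cH(t)=\E_t\int\ell(x)\dd x.
\]
For $\theta=0$ the integrand equals $|g_t||h|$. In that case $\cH$ counts particles outside and holes inside the Fermi sea, with a weight that vanishes at the Fermi surface.

\begin{lem}\label{lem:coercive}
Let $\sigma(x)=\int|h|\dd v$ and $q=1+\frac2d$. Then $\ell\geq0$, and for every value of $F$:
\begin{itemize}
\item[(a)] $\sigma^2\ls\ell$ where $\ell\leq1$, and $\sigma^q\ls\ell$ where $\ell>1$. Moreover $\norm{h}_{L^1}^2\ls\int\ell\dd x$.
\item[(b)] There is $c_f>0$ such that $\int_{|v|\geq L}|h|\leq\kappa^{-1}\int\ell\dd x+C_\kappa e^{-c_fL^2}$ for all $\kappa>0$ and $L\geq1$.
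\end{itemize}
\end{lem}

\begin{proof}
The convex function $\Pi(g)=\max_{0\leq u\leq1}(\theta\fs(u)-gu)$ has derivative $-n_\theta(g)$, and the maximum is attained at $u=n_\theta(g)$. So the integrand $\iota$ of $\ell$ is non-negative, and $\pm\kappa h-\iota\leq\Pi(g\mp\kappa)-\Pi(g)\mp\kappa f$. As $n_\theta$ is decreasing,
\[
|h|\leq\iota/\kappa+n_\theta(g-\kappa)-n_\theta(g+\kappa).
\]
This gives (b). The $v$-integral of the last difference is $\ls\kappa+\kappa^{d/2}$. For $\theta=0$ and small $\kappa$, this uses $\nabla_vg\neq0$ on the compact set $\{g=0\}$. Choosing $\kappa=\ell^{1/2}$ or $\kappa=\ell^{2/(d+2)}$ yields the pointwise bounds in (a). The last bound follows from these, Jensen's inequality and $\norm h_{L^1}\leq2$.
\end{proof}

The functional that we propagate is
\begin{equation}\label{alpha}
\alpha(t):=\lr{\mu(b_t)}_t-\int b_tf_t+(E_N-\mathcal E)-\theta(S_N-\mathcal S),\qquad\alpha(0)=\delta_N.
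\end{equation}
As in \cite{Bo}, the energy difference is there to control the kinetic energy of the misplaced particles. Its effect is that only the bounded symbol $b$ has to be differentiated in time. For $\theta>0$, $\alpha$ plays the role of a relative entropy, as in \cite{Ya,NY,JW}.

\begin{prop}\label{prop:lower}
There is a constant $C_0$ such that $\cH(t)\leq\alpha(t)+C_0\e^{1/10}$ on $[0,T]$.
\end{prop}

Fix a smooth radial function $0\leq\chi\leq1$ with $\chi(\xi)=1$ for $|\xi|\leq1$ and $\chi(\xi)=0$ for $|\xi|\geq2$. Let $V^K$ have the Fourier coefficients $\chi(k/K)\widehat V(k)$, and set
\[
b^L=\chi(v/L)\,b,\qquad\cD=\partial_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v.
\]

\begin{prop}\label{prop:alpha}
Let $L\geq1$, and let $1\leq K\leq\e^{-1/2}$ be a power of two. Then
\[
\alpha(t)-\alpha(0)=\gamma_a(t)-\gamma_a(0)+\int_0^t(\gamma_b+\gamma_c+\gamma_d)\dd t'+O\big(LK^C\e^{1/10}+K^{-1}\big),
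\]
where
\begin{align*}
\gamma_a&=\E_t\int(b-b^L)h,\\
\gamma_b&=\E_t\int(\cD b^L+\partial_tU)h-\E_t\int\nabla(V^K*\rho_h)\cdot\nabla_v(b^L-b)\,f,\\
\gamma_c&=-\E_t\int\nabla(V^K*\rho_h)\cdot\nabla_vb^L\,h,\\
\gamma_d&=\tfrac i\e\big\langle\mu_2\big([(V-V^K)(x_1-x_2),\Op(b^L)_1]\big)\big\rangle_t.
\end{align*}
\end{prop}

The term $\gamma_a$ comes from fast particles. The term $\gamma_b$ is linear in $h$, and its main part cancels because $f$ solves \eqref{Vl}. The term $\gamma_c$ is the action of the fluctuating field on the fluctuation itself. It is controlled because $\rho\mapsto\nabla V*\rho$ has order at most zero. Finally, $\gamma_d$ contains all collisions at distances below $K^{-1}$.

\begin{prop}\label{prop:gamma}
For $L$ and $K$ as above and $t\in[0,T]$,
\begin{gather*}
|\gamma_a(t)|-\tfrac12\cH(t)\ls e^{-c_fL^2},\qquad|\gamma_b(t)|\ls\cH(t)+e^{-c_fL^2},\qquad|\gamma_c(t)|\ls L\,\cH(t),\\
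\Big|\int_0^t\gamma_d\dd t'\Big|\ls L^CK^{-c}|\log\e|^2.
\end{gather*}
\end{prop}

The last bound is the main step. Of the state it uses only antisymmetry and the bound on $E_N$. Distances far below $\e$ are handled by integration by parts, following \cite{Bo,Pi2}. On each remaining scale we replace the collision operator by its average along the free flow. The difference is a time derivative up to a small error, much as for the corrected functional in \cite{Pi2}. The average turns out to be small in operator norm (Lemma \ref{lem:res}). This is a many-body relative of velocity averaging \cite{GLPS}.

\begin{proof}[Proof of Theorem \ref{thm}]
Take for $K$ a power of two comparable to a sufficiently small power of $\e^{-1}$. Then the error in Proposition \ref{prop:alpha} and the integral of $\gamma_d$ are $\ls L^C\e^c$, where we may assume $c\leq\frac1{10}$. Let $\tilde\alpha=\alpha+C_0\e^{1/10}\geq\cH\geq0$ and $\vartheta=(\delta_N)_++\e^c$. After absorbing $\frac12\cH(t)\leq\frac12\tilde\alpha(t)$, the propositions give
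\[
\tilde\alpha(t)\ls L^C\vartheta+e^{-c_fL^2}+L\int_0^t\tilde\alpha\dd t'.
\]
By Gr\"onwall's lemma, $\tilde\alpha(t)\ls e^{C_1L}(\vartheta+e^{-c_fL^2})$ with $C_1$ independent of $L$ and $N$. Since $N$ is large, $\vartheta<1$. The choice $L=1+(|\log\vartheta|/c_f)^{1/2}$ yields
\begin{equation}\label{final}
\cH(t)\leq\tilde\alpha(t)\ls\vartheta^{1/2}.
\end{equation}
By Lemmas \ref{lem:F} and \ref{lem:coercive}(a), the squared norm in \eqref{T1} is $\ls\norm\varphi_{C^{d+3}}^2(\e^{1/5}+\cH(t))$. This proves \eqref{T1}. The expectation in \eqref{T2} equals $\lr{\mu(\varphi^1)\cdots\mu(\varphi^n)}_t+O(N^{-1})$. The factors are uniformly bounded, so \eqref{T1} can be applied to one after the other.
\end{proof}

\begin{cor}\label{cor:trace}
Let $\gamma^{(1)}_t$ be the one-particle density matrix of $\Gamma_t$, with trace $N$. Then $N^{-1}\Tr|\gamma^{(1)}_t-\Ob(f_t)|\to0$ uniformly on $[0,T]$.
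\end{cor}

\begin{proof}
Write $\gamma=\gamma_t^{(1)}$ and $\omega=\Ob(f_t)$. Both have trace $N$, lie between $0$ and $1$, and have kinetic energy $\ls N$. Splitting at $|\pp|=R$ gives $\Tr|\gamma-\omega|\ls(NR^d)^{1/2}\norm{\gamma-\omega}_\HS+N/R$ for $R\geq1$. So it suffices to show $\norm{\gamma-\omega}_\HS^2=o(N)$.

For $\theta=0$ we have $\norm{\gamma-\omega}_\HS^2\leq2\Tr\gamma(1-\omega)\leq2N\E_t\norm h_{L^1}$. For $\theta>0$ let $G=\Ob(g_t)$, so that $\norm{n_\theta(G)-\omega}_\HS^2=o(N)$. Since $\fs''\leq-4$, expansion in the eigenbases of $\gamma$ and $G$ gives
\[
2\theta\norm{\gamma-n_\theta(G)}_\HS^2\leq\Tr G\gamma-\theta\Tr\fs(\gamma)+\Tr\Pi(G).
\]
Here $\Tr\fs(\gamma)\geq NS_N$ by subadditivity of the entropy, and $\Tr\Pi(G)\leq N\int\Pi(g_t)$ by convexity. By \eqref{lower} below, the right side is thus at most $N(\alpha(t)+O(\e^{1/10}))$. In both cases \eqref{final} concludes the proof.
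\end{proof}

\section{Proofs of the propositions}\label{sec:prop}
\subsection{Preliminaries}
We use the fermionic creation and annihilation operators $a^*(\psi)$ and $a(\psi)$, with $a_p=a(e_p)$. The Pauli principle enters through $\norm{a(\psi)}=\norm\psi$. For a one-particle operator $X$, the bound of \cite[Lemma 3.1]{BPS} reads, on $N$-particle states,
\begin{equation}\label{HS}
\norm{\mu_1(X)}\leq\min\{\norm X,N^{-1/2}\norm X_\HS\}.
\end{equation}
The next lemma is a form of Erdahl's $T_2$ representability condition \cite{Er}. Anticommutators of cubic operators were used for a related purpose in \cite{Ch}.

\begin{lem}\label{lem:T2}
For a finitely supported function $\beta=\beta(p',r,r')$ on $(\Z^d)^3$, let
\[
\mathsf C=\sum_{p',r,r'}\beta\,a^*_{p'}a_{r'}a_r,\quad
\mathsf A_{p'}=\sum_{r,r'}\beta\,a_{r'}a_r,\quad
\mathsf B_r=\sum_{p',r'}\beta\,a^*_{p'}a_{r'},\quad
\mathsf B'_{r'}=\sum_{p',r}\beta\,a^*_{p'}a_r.
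\]
Then $\mathsf C^*\mathsf C\leq\sum_{p'}\mathsf A_{p'}^*\mathsf A_{p'}+2\sum_r\mathsf B_r\mathsf B_r^*+2\sum_{r'}\mathsf B'_{r'}(\mathsf B'_{r'})^*$.
\end{lem}

\begin{proof}
Antisymmetrising $\beta$ in $(r,r')$ leaves $\mathsf C$ and $\mathsf A_{p'}$ unchanged and turns $\mathsf B_r$ into $\frac12(\mathsf B_r-\mathsf B'_r)$. It therefore suffices to prove $\mathsf C^*\mathsf C\leq\sum\mathsf A_p^*\mathsf A_p+4\sum\mathsf B_r\mathsf B_r^*$ for antisymmetric $\beta$. From $\mathsf C=\sum_pa_p^*\mathsf A_p$ and the anticommutation relations,
\begin{align*}
\mathsf C^*\mathsf C+\mathsf C\mathsf C^*&=\sum_p\mathsf A_p^*\mathsf A_p+\sum_{p,p'}a_p^*[\mathsf A_p,\mathsf A_{p'}^*]a_{p'},\\
[\mathsf A_p,\mathsf A^*_{p'}]&=4\sum_{r,r',r''}\beta(p,r,r')\overline{\beta(p',r,r'')}\,a_{r'}a^*_{r''}-2\sum_{r,r'}\beta(p,r,r')\overline{\beta(p',r,r')}.
\end{align*}
The first part of the commutator contributes $4\sum_r\mathsf B_r\mathsf B_r^*$. The second contributes a non-positive operator.
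\end{proof}

We also need the large sieve inequality, with Gallagher's proof \cite{Ga}.

\begin{lem}\label{lem:sieve}
Let $(\lambda_p)$ be a finite family of real numbers, at most $\mathfrak n$ of which lie in any interval of length $1/\tau$. For every square integrable function $Y$ with values in a Hilbert space,
\[
\sum_p\Big\lVert\frac1\tau\int_0^\tau e^{iu\lambda_p}Y(u)\dd u\Big\rVert^2\ls\frac{\mathfrak n}\tau\int_0^\tau\norm{Y(u)}^2\dd u.
\]
\end{lem}

\begin{proof}
Let $\widetilde Y(\lambda')=\int_0^\tau e^{iu\lambda'}Y(u)\dd u$. On an interval $I$ of length $1/\tau$ we have $\sup_I\norm{\widetilde Y}^2\ls\tau\int_I\norm{\widetilde Y}^2+\tau^{-1}\int_I\norm{\widetilde Y'}^2$. Sum over a partition of $\R$ and use Plancherel's theorem.
\end{proof}

If $\Phi$ is supported in $\{|\xi|\leq2\}$ and $\Lambda\geq1$, Poisson summation shows that $u=\sum_k\Phi(k/\Lambda)e_k$ obeys $|u(x)|\ls\Lambda^d\lr{\Lambda x}^{-2d}\norm\Phi_{C^{2d}}$ for $x\in[-\pi,\pi]^d$. Hence
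\begin{equation}\label{Poisson}
\norm u_{L^1}+\Lambda^{-d/2}\norm{\lr{\Lambda x}^du}_{L^2}\ls\norm\Phi_{C^{2d}}.
\end{equation}
We decompose $V=\sum_\Lambda V_\Lambda$, where $V_\Lambda=V^\Lambda-V^{\Lambda/2}$ and $\Lambda=1,2,4,\dots$. Since $s\leq d-1$,
\[
\widehat V_\Lambda(k)=\Lambda^{-1}\nu_\Lambda(k/\Lambda)
\]
with even functions $\nu_\Lambda$ that are supported in $\{\frac12\leq|\xi|\leq2\}$ and uniformly bounded in every $C^n$. In particular $\sum_\Lambda|V_\Lambda(x)|\ls|x|^{1-d}$, so the series converges in the sense of forms on $H^1$. Write $V_\Lambda=\Delta\mathfrak h_\Lambda$. By \eqref{Poisson},
\begin{equation}\label{dyadic}
\norm{\nabla V_\Lambda}_{L^1}\ls1,\qquad\norm{\lr{\Lambda x}^dV_\Lambda}_{L^2}\ls\Lambda^{\frac d2-1},\qquad\norm{\lr{\Lambda x}^d\nabla\mathfrak h_\Lambda}_{L^2}\ls\Lambda^{\frac d2-2}.
\end{equation}

\subsection{A priori estimates}\label{sec:apriori}
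With the heat kernel $\mathcal K_u=\sum_ke^{-u|k|^2}e_k\geq0$ and a constant $\lambda'>0$,
\begin{equation}\label{heat}
V=\lambda'\int_0^\infty u^{\frac{d-s}2-1}(\mathcal K_u-1)\dd u.
\end{equation}
So $V$ is bounded below, and conservation of energy gives, for all $t$,
\begin{equation}\label{apriori}
\lr{|\pp_1|^2}_t+\lr{|V(x_1-x_2)|}_t\ls1.
\end{equation}
We use the identity $\frac{\mathrm d}{\mathrm dt}\lr A_t=\frac i\e\lr{[H,A]}_t$ only for operators $A$ such that $A$ and $A^*$ are bounded on $H^1$. The commutator is then understood as a form.

\begin{proof}[Proof of Lemma \ref{lem:F}]
Call $Mn+\{0,\dots,M-1\}^d$ the $n$th block. The operator $\Ob(|v|^2)$ is a function of $\pp$ that is constant on each block, and it differs from $|\pp|^2$ by $O(\e^{1/4}\lr\pp)$. This gives the second claim.

For the first, it suffices to prove the bound $\e^{1/10}\lr k\norm w_{C^1}$ for $\varphi=e_k(x)w(v)$ and to sum over $k$. Let $\norm w_{C^1}=1$. Let $\overline w$ multiply the $n$th block by $w(\e Mn)$, and define $\mathsf S_k\phi_{y,n}=e^{ik\cdot y}\phi_{y,n}$. Then
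\[
\norm{\Op(\varphi)-e_k\overline w}+\norm{\Ob(\varphi)-\mathsf S_k\overline w}\ls\lr k\e^{1/4}.
\]
Within each block, $\mathsf S_k$ is the cyclic shift $p\mapsto p+k$ modulo $M$. Hence $X=(e_k-\mathsf S_k)\overline w$ annihilates all but a fraction $O(|k|/M)$ of the plane waves of a block. By \eqref{HS} and \eqref{apriori}, for $R\geq1$,
\[
\norm{\mu_1(X)}_t\leq N^{-\frac12}\norm{X\mathbf 1_{|\pp|\leq R}}_\HS+2\norm{\mathbf 1_{|\pp_1|>R}}_t\ls R^{\frac d2}\lr k\e^{\frac14}+R^{-1}.
\]
Take $R=\e^{-1/10}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
Let $\widetilde V$ be the part $u\geq\e^2$ of the integral \eqref{heat}. Its Fourier coefficients are non-negative and differ from those of $V$ by $O(\e)$. Moreover $V\geq\widetilde V-O(\e)$ pointwise, and $\widetilde V(0)\ls\e^{-s}\leq N\e$. The $\widetilde V$-energy of the signed measure $N^{-1}\sum_j\delta_{x_j}-\rho_f$ is non-negative. Expanding it, and using that $\rho_f$ is smooth, we obtain
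\[
\frac\cV N\geq\frac1N\sum_jU(x_j)-\frac12\int U\rho_f\dd x-O(\e).
\]
By Lemma \ref{lem:F}, this implies $E_N-\mathcal E\geq\E_t\int(\frac12|v|^2+U)h-O(\e^{1/10})$. We add the terms with $b$ and use the same lemma again:
\begin{equation}\label{lower}
\E_t\int g_th-\theta(S_N-\mathcal S)\leq\alpha(t)+O(\e^{1/10}).
\end{equation}

It remains to show $S_N\leq\E_t\int\fs(F)+O(N^{-1/8})$. The entropy $NS_N$ is at most the Shannon entropy of the diagonal of $\Gamma_t$ in the basis of Slater determinants built from the $\phi_{y,n}$. The number of these determinants with given $F$ is $\prod_B\binom{J^{2d}}{\mathcal N_B}\leq\exp(N\int\fs(F))$. By the chain rule and subadditivity, $NS_N-N\E_t\int\fs(F)$ is therefore at most the sum of the entropies of the variables $\mathcal N_B$.

A non-negative integer variable with mean $u$ has entropy at most $(1+u)\log(1+u)-u\log u\ls u^{3/4}$. Let $v_B$ be a velocity in $B$. H\"older's inequality, Lemma \ref{lem:F} and \eqref{apriori} give
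\[
\sum_B(\E_t\mathcal N_B)^{\frac34}\leq\Big(\sum_B\lr{v_B}^2\E_t\mathcal N_B\Big)^{\frac34}\Big(\sum_B\lr{v_B}^{-6}\Big)^{\frac14}\ls N^{\frac34}(NJ^{-2d})^{\frac14}\leq N^{\frac78}.
\]
This completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:alpha}}
Only the first two terms of \eqref{alpha} depend on time. By Lemma \ref{lem:F}, the contribution of $b-b^L$ to them is $\gamma_a+O(\e^{1/10})$. Let $\varphi=b^L$. The definition of $\Op$ gives the exact identities
\begin{gather*}
\tfrac i\e[\tfrac12|\pp|^2,\Op(\varphi)]=\Op(v\cdot\nabla_x\varphi),\qquad\tfrac i\e[e_k,\Op(\varphi)]=\Op(e_k\varphi^{(k)}),\\
\varphi^{(k)}(x,v):=\tfrac i\e\big(\varphi(x,v-\tfrac{\e k}2)-\varphi(x,v+\tfrac{\e k}2)\big).
\end{gather*}
Here $\varphi^{(k)}=-ik\cdot\nabla_v\varphi+O(\e|k|^2)$ in $C^{d+3}$. Hence
\[
\tfrac{\mathrm d}{\mathrm dt}\lr{\mu(\varphi)}_t=\lr{\mu(\partial_t\varphi+v\cdot\nabla_x\varphi)}_t+\sum_k\widehat{V^K}(k)\big\langle\mu_2\big(\Op(e_k\varphi^{(k)})\otimes e_{-k}\big)\big\rangle_t+\gamma_d.
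\]
We insert $\mu_2(X\otimes X')=\mu_1(X)\mu_1(X')-N^{-1}\mu_1(XX')$. Then we apply Lemma \ref{lem:F} to the right factor and to the adjoint of the left one, bounding the other factor in operator norm. As $|k|\leq2K$, this yields
\[
\tfrac{\mathrm d}{\mathrm dt}\lr{\mu(\varphi)}_t=\E_t\int\big(\partial_t\varphi+v\cdot\nabla_x\varphi-\nabla(V^K*\rho_F)\cdot\nabla_v\varphi\big)F+\gamma_d+O(LK^C\e^{1/10}).
\]
We subtract $\frac{\mathrm d}{\mathrm dt}\int\varphi f=\int(\cD\varphi)f$ and use $\nabla V^K*\rho_f=\nabla U+O(K^{-1})$. Up to the admitted errors, the difference is
\[
\E_t\int(\cD b^L)h-\E_t\int\nabla(V^K*\rho_h)\cdot\big(h\nabla_vb^L+f\nabla_v(b^L-b)+f\nabla_vb\big)+\gamma_d.
\]
Since $f\nabla_vg=-\nabla_v\Pi(g)$, equation \eqref{b} implies $\int f\nabla_vb\dd v=-j$, where $j=\int vf\dd v$. By the continuity equation $\partial_t\rho_f=-\operatorname{div}j$, the term with $f\nabla_vb$ equals
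\[
\E_t\int\nabla(V^K*\rho_h)\cdot j\dd x=\E_t\int(V^K*\partial_t\rho_f)\rho_h\dd x=\E_t\int(\partial_tU)h+O(K^{-1}).
\]
Collecting terms gives $\gamma_b+\gamma_c+\gamma_d$.\qed

\subsection{Proof of Proposition \ref{prop:gamma}}
The function $i\lambda\xi|\xi|^{s-d}\chi(\xi/K)(1-\chi(2\xi))$ is smooth, and its derivatives of order $n$ are $\ls|\xi|^{-n}$ uniformly in $K$. Mikhlin's multiplier theorem and its transference to the torus \cite{Gr} therefore give, uniformly in $K$,
\begin{equation}\label{CZ}
\norm{\nabla V^K*\rho}_{L^2}\ls\norm\rho_{L^2},\qquad\norm{\nabla V^K*\rho}_{L^q}\ls\norm\rho_{L^q}.
\end{equation}

\subsubsection{Proof of the bounds for $\gamma_a$ and $\gamma_b$}
The bound for $\gamma_a$ is Lemma \ref{lem:coercive}(b) with $\kappa=1+2\sup|b|$. Next, $\cD g=\partial_tU+\cD b$, so that
\[
\cD b^L+\partial_tU=\chi(v/L)\cD g+O(\mathbf 1_{|v|\geq L}).
\]
For $\theta>0$, equation \eqref{Vl} says $\cD g=0$. For $\theta=0$, it says $\cD g=0$ on $\{g=0\}$. Since $\nabla_vg\neq0$ there and $|\cD g|\ls\lr v$, we have $|\cD g|\ls|g|$ everywhere, and so $\E_t\int|\cD g||h|\ls\cH$. The part $|v|\geq L$ is covered by Lemma \ref{lem:coercive}(b).

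In the second term of $\gamma_b$ we have $|\int f\nabla_v(b^L-b)\dd v|\ls e^{-c_fL^2}$, after decreasing $c_f$ if necessary. Also $\E_t\norm{\nabla V^K*\rho_h}_{L^q}\ls1+\cH$ by \eqref{CZ} and Lemma \ref{lem:coercive}(a).\qed

\subsubsection{Proof of the bound for $\gamma_c$}
Fix $F$. Let $I=\int h\nabla_vb^L\dd v$ and $\overline\ell=\int\ell\dd x$. Then $|I|\ls\min\{\sigma,L^d\}$ and $|\rho_h|\leq\sigma$. The dual exponent $q'=1+\frac d2$ satisfies $d(q'-q)\leq q'$, and $d(2-q)\leq2$. Lemma \ref{lem:coercive}(a) thus gives $|I|^2\ls L^2\ell$ and $|I|^{q'}\ls L^{q'}\ell$. By \eqref{CZ},
\[
\Big|\int I\cdot\nabla V^K*\rho_h\dd x\Big|\ls\norm I_{L^2}\norm{\sigma\mathbf 1_{\ell\leq1}}_{L^2}+\norm I_{L^{q'}}\norm{\sigma\mathbf 1_{\ell>1}}_{L^q}\ls L\overline\ell.
\]
Now take the expectation.\qed

\subsubsection{Proof of the bound for $\gamma_d$}
We first estimate the force on observables that involve only bounded velocities.

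\begin{definition}
Let $R\geq1$ and $m\in\Z^d$ with $|m|\leq R$. A one-particle operator is \emph{$R$-regular} if it has the form $X=e_m\Phi(\pp)$, with a smooth $\Phi$ supported in $\{|v|\leq R\}$. A two-particle operator is \emph{$R$-regular at scale} $\Lambda\in[1,R/\e]$ if
\[
X\,e_r\otimes e_{r'}=\sum_k\Phi(k/\Lambda,\e r,\e r')\,e_{r+k+m}\otimes e_{r'-k},
\]
with a smooth $\Phi(\xi,v,v')$ supported in $\{|\xi|\leq2,\ |v|\leq R,\ |v'|\leq R\}$. We call $\Phi$ the symbol of $X$ and write $\norm\Phi_*=\norm\Phi_{C^{4d+2}}$.
\end{definition}

\begin{lem}\label{lem:force}
Let $X$ be an $R$-regular $n$-particle operator, $n\in\{1,2\}$, with symbol $\Phi$. For a function $u$ on $\T^d$ and $y\in\T^d$, let
\[
Y_u(y)=\mu_n\Big(\Big[\sum_{i\leq n}u(x_i-y),X\Big]\Big)
\]
act on the antisymmetric functions of $x_1,\dots,x_{N-1}$, still with the prefactor $N^{-n}$. Then, for every dyadic $\Lambda'$:
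\begin{itemize}
\item[(a)] $\norm{\mu_n(X)}\ls R^C\norm\Phi_*$;
\item[(b)] $\e^{-1}\sup_y\norm{Y_{V_{\Lambda'}}(y)}\ls R^C\norm\Phi_*\lr{\e\Lambda'}^{1/2}$;
\item[(c)] $\e^{-1}|\lr{Y_{V_{\Lambda'}}(x_N)}_t|\ls R^C\norm\Phi_*\lr{\e\Lambda'}^{-1/2}$;
\item[(d)] for $n=2$, $\ \e^{-1}|\lr{[\cV,\mu_2(X)]}_t|\ls R^C\norm\Phi_*\big(|\log\e|+\e^{1/2}\Lambda\big)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\norm\Phi_*=1$. Fourier expansion of $\Phi$ in the velocities gives
\[
X=\int_{\R^{nd}}G_\eta\mathsf T_\eta\dd\eta,\qquad(\mathsf T_\eta\psi)(x)=\psi(x+\e\eta).
\]
For $n=1$, $G_\eta=u_\eta e_m$ with a constant $u_\eta$. For $n=2$, $G_\eta=e_m(x_1)u_\eta(x_1-x_2)$. By \eqref{Poisson},
\begin{equation}\label{ueta}
\int\lr\eta\norm{u_\eta}_{L^1}\dd\eta\ls R^C,\qquad\text{and for }n=2,\quad\int\norm{u_\eta}_{L^2}\dd\eta\ls R^C\Lambda^{d/2}.
\end{equation}
Let $P=\chi(\pp/6R)$, and define $\psi_x$ by $\lr{\psi_x,\psi}=(P\psi)(x)$. Then $\norm{\psi_x}^2\ls NR^d$. For any integrable function $G$ on $\T^{nd}$,
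\[
\mu_n(P^{\otimes n}G\mathsf T_\eta P^{\otimes n})=N^{-n}\int G(x)\,a^*(\psi_{x_1})\cdots a^*(\psi_{x_n})\,a(\psi_{x_n+\e\eta_n})\cdots a(\psi_{x_1+\e\eta_1})\dd x.
\]
So, for any number of particles,
\begin{equation}\label{Pauli}
\norm{\mu_n(P^{\otimes n}G\mathsf T_\eta P^{\otimes n})}\ls R^{nd}\norm G_{L^1}.
\end{equation}
The operator $X$ involves only momenta with $|\e p|\leq4R$. Hence $X=P^{\otimes n}XP^{\otimes n}$, and (a) follows.

(b) Suppose first that $\e\Lambda'\leq1$, and let $u=V_{\Lambda'}$. Multiplication by $u$ changes $\e p$ by at most $2$, so the commutator may again be placed between two factors $P^{\otimes n}$. Taking the commutator multiplies $G_\eta$ by $\sum_i(u(x_i-y)-u(x_i+\e\eta_i-y))$. The product has $L^1$ norm $\ls\e|\eta|\norm{\nabla u}_{L^1}\norm{u_\eta}_{L^1}$. Now use \eqref{dyadic}, \eqref{ueta} and \eqref{Pauli}.

For $\e\Lambda'>1$ we estimate the two halves of the commutator separately. In the formula preceding \eqref{Pauli}, multiplication by a function $u(x_i-y)$ replaces one vector $\psi_x$ by $u(\cdot-y)\psi_x$. The Cauchy--Schwarz inequality with the weight $\lr{x/\e}^{2d}$ and \eqref{Poisson} give
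\[
\int\norm{u\psi_x}\dd x\ls\e^{\frac d2}\norm{\lr{\cdot/\e}^du}_{L^2}\norm{\lr{\cdot/\e}^d\psi_0}_{L^2}\ls\e^{\frac d2}\norm{\lr{\cdot/\e}^du}_{L^2}(NR^d)^{\frac12}.
\]
The left side is invariant under translations of $u$. Therefore
\begin{equation}\label{short}
\sup_y\norm{Y_u(y)}\ls R^C\e^{d/2}\norm{\lr{\cdot/\e}^du}_{L^2}.
\end{equation}
For $u=V_{\Lambda'}$ this is $\ls R^C\e(\e\Lambda')^{\frac d2-1}$ by \eqref{dyadic}. Since $d\leq3$, (b) follows.

(c) By (b) we may assume $\e\Lambda'>1$. As $V_{\Lambda'}=\Delta\mathfrak h_{\Lambda'}$, we have $Y_{V_{\Lambda'}}(y)=-\operatorname{div}_yY_{\nabla\mathfrak h_{\Lambda'}}(y)$. We integrate by parts in $x_N$. This variable does not enter $X$, and the differentiated wave function is still antisymmetric in $x_1,\dots,x_{N-1}$. By \eqref{short}, \eqref{dyadic} and \eqref{apriori},
\[
\e^{-1}|\lr{Y_{V_{\Lambda'}}(x_N)}_t|\ls\e^{-2}\lr{|\pp_N|^2}_t^{1/2}\sup_y\norm{Y_{\nabla\mathfrak h_{\Lambda'}}(y)}\ls R^C(\e\Lambda')^{\frac d2-2}.
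\]

(d) With $V_{12}=V(x_1-x_2)$, symmetry gives
\[
\lr{[\cV,\mu_2(X)]}_t=\sum_{\Lambda'}\lr{Y_{V_{\Lambda'}}(x_N)}_t+\tfrac{N-1}{N^2}\lr{[V_{12},X_{12}]}_t.
\]
By (c), the sum is $\ls R^C\e|\log\e|$. For the last term, apply \eqref{Pauli} to translates of $|G_\eta|^2$. Together with \eqref{ueta}, this gives $\norm{X_{12}}_t+\norm{X_{12}^*}_t\ls R^C\Lambda^{d/2}$.

Next, $|V|\ls\e^{1-d}=\e N$ on $\{|x|>\e\}$, and $\int_{|x|\leq\e}|V|\ls\e$. Hence $\norm{P_1|V_{12}|P_1}\ls\e NR^d$. Since $X=P_1XP_1$, the Cauchy--Schwarz inequality and \eqref{apriori} yield
\[
(\e N)^{-1}|\lr{[V_{12},X_{12}]}_t|\ls R^C(\e N)^{-\frac12}\Lambda^{\frac d2}=R^C\e^{\frac12}\Lambda(\e\Lambda)^{\frac d2-1}.
\]
As $\e\Lambda\leq R$, this proves (d).
\end{proof}

Part (c) gives a bound of order one for each scale below $\e^{-1}$, which is not enough. The gain comes from time averaging. For an operator $A$ on any number of particles, let
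\[
A(u)=e^{iuH_0/\e}Ae^{-iuH_0/\e},\qquad H_0=\tfrac12\sum_j|\pp_j|^2,\qquad\overline A=\frac1\tau\int_0^\tau A(u)\dd u.
\]
Given $R\geq1$ and $|m|\leq R$, let $\B=\{p\in\Z^d:|\e p|\leq10R\}$. We write $\sum^*$ for the sum over all $p,p',r,r'\in\B$ with $p+p'=r+r'+m$. In such a sum,
\[
k=p-r-m=r'-p',\qquad l=r'-p+m=p'-r
\]
denote the direct and the exchanged momentum transfer.

\begin{lem}\label{lem:res}
Let $0<\tau\leq1$ and $y,y',y''\in\R^d$. On $N$-particle states, the operator
\[
Q=N^{-2}\sum\nolimits^*e^{iy''\cdot r}(e^{iy\cdot k}-1)(e^{iy'\cdot l}-1)\,a_p^*a_{p'}^*a_{r'}a_r
\]
satisfies
\[
\norm{\overline Q}\ls R^C\Big[\Big(\frac{|y|+|y'|}\tau\Big)^{1/2}+\Big(\frac\e\tau\Big)^{1/4}\Big].
\]
\end{lem}

We prove this in Section \ref{sec:res}, and first use it to estimate $\gamma_d$.

\medskip\noindent\emph{Step 1: Reduction to one Fourier mode.}
Let $A=e_mw(\pp)$, where $|m|\leq L$, and where $w$ is smooth, independent of time and supported in $\{|v|\leq L\}$, with $\norm w_{C^{4d+3}}\leq1$. We claim that, for all $L\geq1$ and $0\leq t_1\leq t_2\leq T$,
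\begin{equation}\label{claim}
\sum_{\Lambda>K}\Big|\int_{t_1}^{t_2}\tfrac i\e\big\langle\mu_2([V_\Lambda(x_1-x_2),A_1])\big\rangle_t\dd t\Big|\ls L^CK^{-c}|\log\e|^2.
\end{equation}
This suffices. Indeed, $\Op(b^L_t)=\sum_me_mw_{m,t}(\pp)$, where $w_{m,t}$ is supported in $\{|v|\leq2L+|m|\}$. The $C^{4d+3}$ norms of $w_{m,t}$ and $\partial_tw_{m,t}$ are $O(L\lr m^{-n})$ for every $n$. Write $w_{m,t}=w_{m,0}+\int_0^t\partial_tw_{m,t'}\dd t'$ and exchange the time integrals. Then apply \eqref{claim} with $2L+|m|$ in place of $L$, and sum over $m$.

\medskip\noindent\emph{Step 2: Very short distances and fast particles.}
Let $R\geq L$ and $1\leq Z\leq K$ be parameters. The integrand in \eqref{claim} is $\frac i\e\lr{Y_{V_\Lambda}(x_N)}_t$ for the $L$-regular operator $A$. By Lemma \ref{lem:force}(c), the scales $\Lambda>R/\e$ contribute $O(L^CR^{-1/2})$ in total.

Now fix $K<\Lambda\leq R/\e$ and set
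\[
W=\tfrac i\e[V_\Lambda(x_1-x_2),A_1]\,\chi(\pp_2/3R).
\]
By \eqref{apriori}, $\norm{1-\chi(\pp_N/3R)}_t\ls R^{-1}$. Lemma \ref{lem:force}(b) therefore shows that the integrand in \eqref{claim} equals $\lr{\mu_2(W)}_t+O(L^CR^{-1/2})$. The operator $W$ is $6R$-regular at scale $\Lambda$, with symbol
\begin{equation}\label{symbol}
\Phi(\xi,v,v')=i\nu_\Lambda(\xi)\,\frac{w(v)-w(v+\e\Lambda\xi)}{\e\Lambda}\,\chi(v'/3R).
\end{equation}
On its support, $|v|$ and $|v+\e\Lambda\xi|$ are at most $3R$. Writing the difference quotient as an integral of $\xi\cdot\nabla w$ shows that $\norm\Phi_*\ls R^C$.

\medskip\noindent\emph{Step 3: Passing to the time average.}
Let $\tau=Z/\Lambda\leq1$ and $X=\int_0^\tau(1-u/\tau)W(u)\dd u$. Then $\frac i\e[H_0,X]=\overline W-W$, so that
\begin{equation}\label{corrector}
\lr{\mu_2(W)}_t=\lr{\mu_2(\overline W)}_t-\tfrac{\mathrm d}{\mathrm dt}\lr{\mu_2(X)}_t+\tfrac i\e\lr{[\cV,\mu_2(X)]}_t.
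\end{equation}
The symbol of $W(u)$ is $\Phi e^{iu\Omega}$, where
\[
\Omega=(\Lambda\xi+m)\cdot v-\Lambda\xi\cdot v'+\tfrac\e2|\Lambda\xi+m|^2+\tfrac\e2|\Lambda\xi|^2.
\]
For $u\leq\tau$, all derivatives of $u\Omega$ are $\ls RZ$ on the support of $\Phi$. So $X$ is $6R$-regular at scale $\Lambda$, and its symbol has norm $\ls(RZ)^C/\Lambda$. By Lemma \ref{lem:force}(a) and (d), the time integral of the last two terms of \eqref{corrector} is
\[
\ls(RZ)^C\big(\Lambda^{-1}|\log\e|+\e^{1/2}\big)\ls(RZ)^CK^{-1}|\log\e|.
\]

\medskip\noindent\emph{Step 4: The averaged operator.}
All momenta occurring in $W$ lie in $\B$. The monomial $a_p^*a_{p'}^*a_{r'}a_r$ is invariant under the exchange $(p,r)\leftrightarrow(p',r')$, which maps $k$ to $-k-m$. Hence
\[
\mu_2(W)=\frac1{2N^2}\sum\nolimits^*\Big[\Phi\Big(\frac k\Lambda,\e r,\e r'\Big)+\Phi\Big(-\frac{k+m}\Lambda,\e r',\e r\Big)\Big]a_p^*a_{p'}^*a_{r'}a_r.
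\]
We first drop $m$ from the argument of the second $\Phi$. By Fourier expansion of $\Phi$, the error in the bracket is a superposition, of total weight $\ls R^C/\Lambda$, of products of unimodular functions of the single momenta. For such a product, the sum $\sum^*$ has the form $\int e_m(x)a^*(\psi^1_x)a^*(\psi^2_x)a(\psi^3_x)a(\psi^4_x)\dd x$ with $\norm{\psi^j_x}^2=|\B|\ls NR^d$. So the error has operator norm $\ls R^C/K$, and the same holds for its time average.

The remaining coefficient is $\Xi(k/\Lambda,\e r,\e l)$, where
\[
\Xi(\xi,v,v'')=\tfrac12\big[\Phi(\xi,v,v')+\Phi(-\xi,v',v)\big],\qquad v'=v+\e\Lambda\xi+v''.
\]
This function vanishes at $\xi=0$. It also vanishes at $v''=0$: there the cut-offs in \eqref{symbol} equal one on the support, and the two terms are $\pm i\nu_\Lambda(\xi)(w(v)-w(v'))/(\e\Lambda)$. Thus its Fourier representation can be written as
\[
\Xi(\xi,v,v'')=\int\widehat\Xi(\zeta,\eta,\zeta')\,e^{i\eta\cdot v}(e^{i\zeta\cdot\xi}-1)(e^{i\zeta'\cdot v''}-1)\dd\zeta\dd\eta\dd\zeta'.
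\]
Since $\Xi$ is supported in a ball of radius $\ls R$ and $\norm\Xi_*\ls R^C$, we have $\int(1+|\zeta|+|\zeta'|)|\widehat\Xi|\ls R^C$. Apply Lemma \ref{lem:res} with $y=\zeta/\Lambda$, $y'=\e\zeta'$ and $y''=\e\eta$. Because $\Lambda\tau=Z$ and $\e/\tau\leq R/Z$, we find
\[
\norm{\mu_2(\overline W)}\ls R^C(Z^{-1/4}+K^{-1}).
\]

\medskip\noindent\emph{Step 5: Choice of the parameters.}
There are $O(\log(R/\e))$ scales below $R/\e$. So, for some $C\geq1$, the left side of \eqref{claim} is
\[
\ls\log(R/\e)\big[L^CR^{-1/2}+R^CZ^{-1/4}+(RZ)^CK^{-1}|\log\e|\big].
\]
The choice $Z=K^{1/(4C)}$ and $R=LZ^{1/(8C)}$ proves \eqref{claim}.\qed

\subsection{Proof of Lemma \ref{lem:res}}\label{sec:res}
Let $\omega_p=\e|p|^2/2$. Time averaging multiplies the coefficient of $Q$ by
\[
\frac1\tau\int_0^\tau e^{iu(\omega_p+\omega_{p'}-\omega_r-\omega_{r'})}\dd u.
\]
Write $\overline Q=N^{-2}\sum_{p\in\B}a_p^*\mathsf C_p$. For normalised $N$-particle vectors $\Psi$ and $\Psi'$ we have $\sum_p\norm{a_p\Psi'}^2=N$. The Cauchy--Schwarz inequality and Lemma \ref{lem:T2}, applied to each $\mathsf C_p$, give
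\begin{equation}\label{channels}
|\lr{\Psi',\overline Q\Psi}|^2\leq\frac2{N^3}\Big(\sum_{p,r}\norm{\mathsf B_{p,r}^*\Psi}^2+\sum_{p,r'}\norm{(\mathsf B'_{p,r'})^*\Psi}^2+\sum_{p,p'}\norm{\mathsf A_{p,p'}\Psi}^2\Big).
\end{equation}
In each sum, two of the four momenta are now plain summation indices. Their oscillation in time can be exploited by Lemma \ref{lem:sieve}.

\medskip\noindent\emph{The first sum.}
Here $k=p-r-m$ is fixed by $(p,r)$. We keep the factor $e^{iy\cdot k}-1$ and expand $e^{iy'\cdot(r'-p+m)}-1$. Then $\mathsf B_{p,r}$ is a sum of two terms. Up to a unimodular number, each has the form
\[
(e^{iy\cdot k}-1)\,\frac1\tau\int_0^\tau e^{iu(\omega_p-\omega_r)}\mathsf b_k(u)\dd u,\qquad
\mathsf b_k(u)=\sum_{\substack{p',r'\in\B\\r'-p'=k}}z(r')e^{iu(\omega_{p'}-\omega_{r'})}a^*_{p'}a_{r'},
\]
with $z(r')=e^{iy'\cdot r'}$ or $z(r')=1$. The $\mathsf b_k(u)$ are the Fourier coefficients of a function $x\mapsto a^*(\psi^1_x)a(\psi^2_x)$ with $\norm{\psi^j_x}^2=|\B|$. By Parseval's identity,
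\begin{equation}\label{Parseval}
\sum_k\norm{\mathsf b_k(u)^*\Psi}^2\leq|\B|^2\ls N^2R^{2d}.
\end{equation}

Fix $k$ and let $j=k+m=p-r$, so that $|j|\leq20R/\e$. The frequency $\omega_p-\omega_r$ equals $\e j\cdot p$ plus a constant. For $j\neq0$, fix all coordinates of $p$ except one in which $j$ has its largest component. This shows that the number of $p\in\B$ with frequency in a given interval of length $1/\tau$ is
\[
\ls\Big(\frac R\e\Big)^{d-1}\Big(1+\frac1{\e\tau|j|}\Big)\ls\frac{NR^d}{\tau|j|}.
\]
For every $j$ this number is at most $|\B|$, and $\lr{\tau k}\ls R\lr{\tau j}$. So it is $\ls NR^C/\lr{\tau k}$ in all cases. Moreover $|e^{iy\cdot k}-1|^2/\lr{\tau k}\leq2|y|/\tau$. We apply Lemma \ref{lem:sieve} to the sum over $p$, and then \eqref{Parseval} to the sum over $k$:
\[
\sum_{p,r}\norm{\mathsf B^*_{p,r}\Psi}^2\ls N^3R^C|y|/\tau.
\]

\medskip\noindent\emph{The second sum.}
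Now $l=r'-p+m$ is fixed by $(p,r')$. We keep $e^{iy'\cdot l}-1$ and expand $e^{iy''\cdot r}(e^{iy\cdot(p-r-m)}-1)$. The inner sums run over $p'-r=l$ and again satisfy \eqref{Parseval}. For fixed $l$, the frequency $\omega_p-\omega_{r'}$ equals $\e(m-l)\cdot p$ plus a constant. The same count gives the bound $N^3R^C|y'|/\tau$.

\medskip\noindent\emph{The third sum.}
Here the total momentum $n=p+p'-m$ is fixed by $(p,p')$. We expand both brackets. Up to unimodular numbers, $\mathsf A_{p,p'}$ is a sum of four terms of the form
\[
\frac1\tau\int_0^\tau e^{iu(\omega_p+\omega_{p'})}\mathsf a_n(u)\dd u,\qquad
\mathsf a_n(u)=\sum_{\substack{r,r'\in\B\\r+r'=n}}z(r)z'(r')e^{-iu(\omega_r+\omega_{r'})}a_{r'}a_r,
\]
with unimodular $z$ and $z'$ that do not depend on $(p,p')$. As before, $\sum_n\norm{\mathsf a_n(u)\Psi}^2\leq|\B|^2$.

For fixed $n$, the frequency $\omega_p+\omega_{p'}$ equals $\e|p-\frac12(n+m)|^2$ plus a constant. Once $d-1$ coordinates of $p$ are fixed, at most $O(1+(\e\tau)^{-1/2})$ values of the last one place it in a given interval of length $1/\tau$. So Lemma \ref{lem:sieve} applies with $\mathfrak n\ls NR^d(\e/\tau)^{1/2}$, and the third sum is $\ls N^3R^C(\e/\tau)^{1/2}$.

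Inserting the three bounds into \eqref{channels} proves the lemma.\qed

\appendix
\section{Well-posedness of the effective equation}
Theorem \ref{thm} takes a regular solution as given. Every $f_0$ of the form in Definition \ref{def:reg} that does not depend on $x$ is a stationary one. General regular solutions exist locally in time by the usual energy method, because $\norm{\nabla U}_{H^n}\ls\norm{\rho_f}_{H^n}$ for $s\leq d-1$. We only recall the argument, as the proof of the theorem does not use it. See \cite{CJ} for the well-posedness theory in the whole space.

For $\theta>0$, the norm $\norm f_n=\sum_{|a|\leq n}\norm{\lr v^2\partial^af}_{L^2}$ controls $\norm{\rho_f}_{H^n}$. For a fixed large $n_0$ and all $n\geq n_0$ one has $\frac{\mathrm d}{\mathrm dt}\norm f_n\leq C_n(1+\norm f_{n_0})\norm f_n$. This yields a smooth local solution. The function $b$ solves $\cD b=-\partial_tU$ along characteristics whose derivatives are bounded, which gives the bounds of Definition \ref{def:reg}.

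For $\theta=0$, consider Fermi seas $\{|v|<\kappa(t,x,v/|v|)\}$ with a smooth $\kappa>0$. Then \eqref{Vl} becomes
\[
\partial_t\kappa+\kappa\,\omega\cdot\nabla_x\kappa-\kappa^{-1}\nabla U\cdot\nabla_\omega\kappa+\omega\cdot\nabla U=0,\qquad\rho_f=\frac1d\int_{S^{d-1}}\kappa^d\dd\omega.
\]
This is a scalar transport equation on $\T^d\times S^{d-1}$ whose coefficients are as regular as $\kappa$, so the same method applies. One takes $g=\frac12(|v|^2-\kappa^2)$, smoothed near $v=0$.

\section{Initial data}\label{app:data}
\emph{Slater determinants.} Consider determinants for which $\lr{\mu(\varphi)}_0\to\int\varphi f_0$ and $\lr{|\pp_1|^2}_0\to\int|v|^2f_0$. Let $\varrho_N$ be their normalised position densities. Since $V$ is bounded below, the exchange energy per particle is at most $O(N^{-1})$. Hence $N^{-1}\lr\cV_0\leq\frac12\int\varrho_N\,V*\varrho_N+O(N^{-1})$. By the Lieb--Thirring inequality, $\varrho_N$ is bounded in $L^{1+2/d}(\T^d)$, which embeds compactly into $H^{-1/2}(\T^d)$. As $\widehat V(k)\ls\lr k^{-1}$, the direct term converges, and $\limsup E_N\leq\mathcal E$.

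\medskip\noindent\emph{Existence.} Put $\lfloor N\int_Bf_0\rfloor$ particles into each box $B$. Only $O(N^{1/2}(\log N)^2)$ particles are left over, and we place them in free orbitals of bounded velocity. The resulting empirical density $F_N$ converges to $f_0$ in $L^1(\lr v^2\dd x\dd v)$. Let $\Gamma_0$ be the uniform mixture of all determinants with this $F_N$. The proof of Lemma \ref{lem:F} uses only a bound on the kinetic energy, so the previous paragraph applies to any sequence of these determinants. Finally, $\log\binom nj\geq n\fs(j/n)-\log(n+1)$, and only $O(N^{1/2}(\log N)^2)$ boxes are occupied. By Fatou's lemma, $\liminf S_N\geq\mathcal S$. Thus \eqref{data} holds.

\medskip\noindent\emph{Equilibrium states.} Suppose that $b_0$ depends only on $x$. This means that $f_0$ solves the Thomas--Fermi equation at temperature $\theta$ in the external potential $b_0$. Up to a constant, $\delta_N$ is then the free energy per particle of $H+\sum_jb_0(x_j)$. It is minimised by the Gibbs state, or by any ground state if $\theta=0$. Comparison with the states just constructed gives $\limsup\delta_N\leq0$. Subadditivity in the plane wave basis gives $\theta S_N\leq\frac12E_N+O(1)$, so $E_N$ is bounded. Hence A3 holds, and Theorem \ref{thm} describes the evolution after the external potential is switched off.

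\end{document}
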